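\documentclass{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[top=2.5cm,bottom=2.5cm,right=2cm,left=2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\bk}{\mathbf k}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Rea}{Re}
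\DeclareMathOperator{\Ima}{Im}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\par\smallskip}

\title{A uniqueness result for slow travelling waves of Morse index one\\
in the Nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Gross--Pitaevskii equation in the plane, Chiron and Pacherie proved
that the global minimizer of the energy at large fixed momentum is unique up
to the invariances: it is a slow travelling wave $Q_c$ made of two vortices.
We show that a condition on the second variation alone forces the same
conclusion. For small speed $c$, every nonconstant finite energy travelling
wave of Morse index at most one is $Q_c$, up to a translation and a phase
shift. We assume no symmetry, and no bound on the energy, on the momentum or
on the number of vortices. As a consequence, below a fixed line of the
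energy--momentum diagram, every local minimizer is the global one. Moreover,
for small speed, the waves constructed by Bellazzini--Ruiz and by
Gui--Lai--Qin--Wei coincide with $Q_c$.
\end{abstract}

\section{Introduction and statement of the results}

This paper is concerned with the defocusing cubic Schr\"odinger equation, or
Gross--Pitaevskii equation,
\begin{equation}\tag{NLS}
 i\p_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0 ,\qquad \Psi:\R\times\R^2\to\C ,
\end{equation}
with $|\Psi|\to1$ at spatial infinity. Its flow formally preserves the energy
and the momentum
\[
 E(u)=\int_{\R^2}\frac12|\nabla u|^2+\frac14(1-|u|^2)^2 ,\qquad
 P_2(u)=\frac12\int_{\R^2}\langle i\p_2u,u-1\rangle ,
\]
where $\langle a,b\rangle=\Rea(a\bar b)$. We write $\mathcal E$ for the set of
maps in $H^1_{\rm loc}(\R^2,\C)$ with finite energy. The formula for $P_2$ is
valid for travelling waves that tend to $1$ at infinity; see \cite{CM} for its
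extension to $\mathcal E$.

\subsection{Travelling waves for (NLS)}

The function $\Psi=u(x_1,x_2+ct)$ solves (NLS) when
\[
 ({\rm TW}_c)(u):=-ic\,\p_2u-\Delta u-(1-|u|^2)u=0 .
\]
The study of these waves goes back to Jones and Roberts \cite{JR}, and the
first existence proof is due to Bethuel and Saut \cite{BS}. Solutions in
$\mathcal E$ satisfy the Pohozaev identity (see \cite{BGS})
\begin{equation}\label{poho}
 cP_2(u)=\frac12\int_{\R^2}(1-|u|^2)^2 .
\end{equation}
Two variational methods produce travelling waves beyond the perturbative
regime. The first is to minimize the energy at fixed momentum. By
\cite{BGS,CM}, the infimum
$E_{\min}(\mathfrak p)=\inf\{E(u):P_2(u)=\mathfrak p\}$ is attained for all
$\mathfrak p>0$, and $E_{\min}(\mathfrak p)\ls2\pi\ln\mathfrak p+K$ for
$\mathfrak p\gs1$.

The second is a min-max for $E-cP_2$ at fixed speed. The second variation of
this functional at $u$ is
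\[
 \varphi\longmapsto\int_{\R^2}|\nabla\varphi|^2-c\langle i\p_2\varphi,\varphi\rangle
 -(1-|u|^2)|\varphi|^2+2\langle u,\varphi\rangle^2 .
\]
The \emph{Morse index} $\ind(u)$ is the supremum of the dimensions of the real
subspaces of $C_c^\infty(\R^2,\C)$ on which this form is negative definite.

\begin{theorem}[\cite{BR} for almost every $c$, \cite{GLQW} for every $c$]
\label{thMP}
For $0<c<\sqrt2$, there is a nonconstant $u\in\mathcal E$ with
$({\rm TW}_c)(u)=0$ and $\ind(u)\ls1$.
\end{theorem}

\subsection{The two vortex branch}

Let $V_1=f(r)e^{i\vartheta}$ be the radial solution of degree one, with $f>0$
for $r>0$ and $f\to1$ at infinity, of the Ginzburg--Landau equation
\begin{equation}\tag{GL}
 \Delta v+(1-|v|^2)v=0 ,
\end{equation}
and let $V_{-1}=\overline{V_1}$. Chiron and Pacherie built a branch of slow
waves from these two vortices.

\begin{theorem}[\cite{CP1,CP2}]\label{thQ}
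For small $c>0$, there is a solution $Q_c\in\mathcal E$ of
$({\rm TW}_c)(Q_c)=0$ such that, as $c\to0$,
\[
 \|Q_c-V_1(\cdot-d_ce_1)V_{-1}(\cdot+d_ce_1)\|_{L^\infty(\R^2)}\to0,\qquad cd_c\to1 .
\]
The map $c\mapsto Q_c$ is continuous in $L^\infty(\R^2)$, and
$\mathcal P:c\mapsto P_2(Q_c)$ is strictly decreasing and tends to $+\infty$
as $c\to0$.
\end{theorem}

They then characterized this branch by its energy.

\begin{theorem}[\cite{CP3}]\label{thCP}
For large $\mathfrak p$, every minimizer for $E_{\min}(\mathfrak p)$ equals
$Q_{\mathcal P^{-1}(\mathfrak p)}$ up to a translation and a phase shift. For
each $\Lambda_0>0$, the same is true of every travelling wave that is even in
$x_1$, has momentum $\mathfrak p\gs\mathfrak p_0(\Lambda_0)$ and has energy at
most $2\pi\ln\mathfrak p+\Lambda_0$.
\end{theorem}

The proof starts from the energy bound, which leaves room for two vortices
only. It then applies a coercivity estimate whose constant is uniform in $c$
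only for even functions. Neither hypothesis is known for a local minimizer, or
for the waves of Theorem \ref{thMP}. Whether the mountain pass solutions lie
on the branch $Q_c$ is discussed in \cite{CP3} and left open there, one
obstacle being the lack of energy bounds for the solutions of \cite{BR}. The
estimate of \cite{GLQW} does not provide what is needed: it bounds the energy
by the index \emph{and} the action, for speeds in a compact subset of
$]0,\sqrt2[$.

\subsection{A uniqueness result without symmetry or energy bound}

Our main result removes both hypotheses for waves of index at most one.

\begin{theorem}\label{main}
There exists $c_0>0$ such that, if $0<c<c_0$ and if a nonconstant function
$u\in\mathcal E$ satisfies
\begin{enumerate}
\item $({\rm TW}_c)(u)=0$,
\item $\ind(u)\ls1$,
\end{enumerate}
then $u=Q_c(\cdot-X)e^{i\gamma}$ for some $X\in\R^2$ and $\gamma\in\R$.
Moreover, $\ind(Q_c)=1$.
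\end{theorem}

Hypothesis {\it 2.}\ cannot simply be dropped, since Liu and Wei \cite{LW}
constructed slow waves with more than two vortices. Theorem \ref{main} shows
that the waves of Theorem \ref{thMP} are $Q_c$ for small $c$. In particular,
so are the waves of least action among those of index at most one, obtained in
\cite[Theorem 1.4]{GLQW}.

We say that $u\in\mathcal E$ is a \emph{local minimizer at fixed momentum} if
$E(u+\varphi)\gs E(u)$ for all $\varphi\in C_c^\infty(\R^2,\C)$ that are small
in $H^1$ and satisfy $P_2(u+\varphi)=P_2(u)$.

\begin{corollary}\label{cor}
There exists $\varepsilon_0>0$ such that, if $u$ is a local minimizer at fixed
momentum and
\[
 0<E(u)\ls\varepsilon_0P_2(u),
\]
then $u=Q_c(\cdot-X)e^{i\gamma}$ for some $X\in\R^2$ and $\gamma\in\R$, with
$c=\mathcal P^{-1}(P_2(u))$. Furthermore, $u$ is a global minimizer.
\end{corollary}

\begin{proof}
We have $P_2(u+\varphi)-P_2(u)=\int\langle i\p_2u,\varphi\rangle
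+\frac12\langle i\p_2\varphi,\varphi\rangle$, and $\p_2u\not\equiv0$ because
$0<E(u)<\infty$. By the Lagrange multiplier rule, $({\rm TW}_c)(u)=0$ for some
$c\in\R$, and the second variation is nonnegative on the hyperplane
$\{\int\langle i\p_2u,\varphi\rangle=0\}$. Hence $\ind(u)\ls1$. A solution in
$\mathcal E$ with $|u|\equiv1$ is constant, so \eqref{poho} gives
$0<c\ls2E(u)/P_2(u)\ls2\varepsilon_0$, and Theorem \ref{main} applies. A
global minimizer with the same momentum satisfies the same hypotheses, so it
is also $Q_c$ up to the invariances.
\end{proof}

Since $E_{\min}(\mathfrak p)=O(\ln\mathfrak p)$, this contains the uniqueness
of the global minimizer in Theorem \ref{thCP}, which our proof does not use.
The energy is now allowed to grow linearly with the momentum.

\subsection{Reduction to the Ginzburg--Landau equation}\label{ssred}

Let $u\in\mathcal E$ solve $({\rm TW}_c)(u)=0$ with $0<c<\sqrt2$, and set
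\begin{equation}\label{transf}
 k=\frac{c}{\sqrt{4+c^2}},\qquad
 v(x)=\sqrt{1-k^2}\,e^{ikx_2}\,u\big(\sqrt{1-k^2}\,x\big).
\end{equation}
Then $v$ solves (GL). The same change of variables turns the second variation
into a positive multiple of
\[
 \cB_v(\xi)=\int_{\R^2}\langle\xi,L_v\xi\rangle,\qquad
 L_v\xi=-\Delta\xi-(1-|v|^2)\xi+2\langle v,\xi\rangle v ,
\]
so $u$ and $v$ have the same index. We call $v$ \emph{stable} in an open set
$\Omega$ if $\cB_v\gs0$ on $C_c^\infty(\Omega,\C)$.

By a \emph{wave} with wave vector $\bk\in\R^2$, $0<k=|\bk|<1$, we mean a
solution of (GL) in $\R^2$ of the form
\[
 v=\sqrt{1-k^2}\,e^{i\bk\cdot x}u_*,\qquad
 |\nabla u_*|+\big|1-|u_*|\big|=O(|x|^{-2})\quad\text{as }|x|\to\infty .
\]
By the decay estimates of Gravejat \cite{Gra}, \eqref{transf} defines a wave.
Its modulus is not constant if $u$ is not constant.

Throughout, $\delta>0$ is a small universal constant and $\Lambda=1/\delta$. A
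sequence of waves $(v_n)$ with $\bk_n\to0$ is a \emph{pair sequence} if, for
large $n$, $v_n$ has exactly two zeros $a_n^\pm$, if $|a_n^+-a_n^-|\to\infty$,
and if
\begin{itemize}
\item $e^{-i\gamma_n^\pm}v_n(a_n^\pm+\cdot)\to V_{\pm1}$ in
$C^1_{\rm loc}(\R^2)$ for some phases $\gamma_n^\pm$,
\item $1-|v_n|^2<\delta$ outside $B(a_n^+,\Lambda)\cup B(a_n^-,\Lambda)$.
\end{itemize}
Theorem \ref{main} follows from the next two statements.

\begin{proposition}\label{uniq}
If two pair sequences $(v_n)$ and $(\tilde v_n)$ have the same zeros
$a_n^\pm$, then $v_n/\tilde v_n$ is constant for large $n$.
\end{proposition}

\begin{proposition}\label{struct}
Let $(v_n)$ be waves of nonconstant modulus, with $\bk_n=(0,k_n)\to0$ and
$\ind(v_n)\ls1$. Then some subsequence is a pair sequence, and $\ind(v_n)=1$
along it.
\end{proposition}

The difficulty in Proposition \ref{struct} is that nothing bounds the size of
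the set where $|v_n|$ is far from $1$, nor describes $v_n$ there. An essential
input is a recent computation of Liu and Zhao \cite{LZ}, made to classify the
stable solutions of (GL) with $|v|\to1$. Their theorem does not apply to our
waves, nor a priori to the local limits of these waves. We use instead the
pointwise inequality behind it (Lemma \ref{LZ}), whose proof in \cite{LZ}
includes a verification of signs by interval arithmetic. We also borrow two
classical ideas. One is to identify vortex configurations through the Hopf
differential \cite[Chapter VII]{BBH}. The other is that the harmonicity of the
interaction energy makes vortex configurations unstable, as in the work of
Serfaty \cite{Ser}.

\bigbreak
Section \ref{sec2} contains the proof of Proposition \ref{uniq}. In Section
\ref{sec3} we prove Proposition \ref{struct} and deduce Theorem \ref{main}.
Subsection \ref{ssrem} describes what remains open.

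\section{Proof of the local uniqueness result (Proposition \ref{uniq})}
\label{sec2}

As in \cite{CP3}, we compare two solutions with the same vortices. We do not
use any coercivity estimate. The difference is measured through quantities
that are invariant under phase shifts, so the relative phase of the two
vortices plays no role and no symmetry is needed. An $L^6$ estimate bounds the
difference everywhere by its size near the zeros and by the difference of the
wave vectors. A blow-up argument then shows that both vanish.

\subsection{Some properties of vortices and waves}

For a wave $v$, we write $\rho=|v|$, $\eta=1-\rho^2$ and
$J=\langle iv,\nabla v\rangle$. Where $v\neq0$, $\theta$ is a local phase, so
that $J=\rho^2\nabla\theta$. Equation (GL) gives
\begin{equation}\label{hydro}
 \dive J=0,\qquad \big(1-\tfrac12\Delta\big)\eta=|\nabla v|^2+\eta^2 .
\end{equation}
The letter $K$ denotes universal constants, which are independent of $\delta$
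unless we say otherwise. Constants that may depend on $\delta$ are written
$K_\delta$.

\begin{lemma}[\cite{HH}, {\cite[Lemma A.1]{GPS}}, {\cite[Theorem 3.2]{PR}}]
\label{vortex}
We have $f'>0$ on $[0,\infty[$, so that $V_1$ is a diffeomorphism from $\R^2$
onto the open unit disc. At infinity, $1-f=\frac1{2r^2}+O(r^{-4})$,
$f'=r^{-3}+O(r^{-5})$ and $f''=O(r^{-4})$. The bounded solutions of
$L_{V_1}\varphi=0$ are the real linear combinations of $iV_1$, $\p_1V_1$ and
$\p_2V_1$.
\end{lemma}

\begin{lemma}\label{point}
Every wave satisfies $0<\eta\ls1$ and
\[
 |\nabla v|^2\ls\eta,\qquad |D^2v|\ls K\sqrt\eta,\qquad
 |\nabla\eta|+|D^2\eta|\ls K\eta .
\]
In particular, $\eta(y)\ls e^{K|x-y|}\eta(x)$ for all $x,y\in\R^2$.
\end{lemma}

\begin{proof}
The first bound on $\nabla v$ is due to Smyrnelis \cite{Smy}. For a wave,
$\eta>0$ follows from the maximum principle, since
$-\Delta\eta+2\rho^2\eta=2|\nabla v|^2$ and $\eta\to k^2$. Likewise
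$\Pi=|\nabla v|^2-\eta$ satisfies $\Delta\Pi\gs2\rho^2\Pi$ and tends to
$-k^4$, so $\Pi\ls0$. Hence $|\Delta\eta|\ls2\eta$, and the Harnack inequality
and interior estimates give $|\nabla\eta|\ls K\eta$. Interior estimates for
$L_v\p_jv=0$ then give the bound on $D^2v$. Finally, Schauder estimates for
\eqref{hydro} give the bound on $D^2\eta$.
\end{proof}

\begin{lemma}\label{liouville}
Let $\varphi$ solve $L_{V_1}\varphi=0$ in $\R^2$ with $\varphi(0)=0$, and write
$\varphi=V_1(\alpha+i\beta)$ for $x\ne0$. Assume that, on $\{|x|>\Lambda\}$,
$\alpha\in W^{1,6}$ and $\nabla\beta-\kappa\in L^6$ for some $\kappa\in\R^2$.
Then $\kappa=0$ and $\varphi\in\R\,iV_1$.
\end{lemma}

\begin{proof}
The real functions $\alpha$ and $\beta$ satisfy
\[
 -\Delta\alpha-2\frac{f'}f\p_r\alpha+2f^2\alpha=-2\nabla\vartheta\cdot\nabla\beta,
 \qquad \dive I=0,\qquad I=f^2(\nabla\beta+2\alpha\nabla\vartheta).
\]
The field $I=\langle i\varphi,\nabla V_1\rangle+\langle iV_1,\nabla\varphi\rangle$
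is smooth and divergence free in the whole plane. Local $W^{2,6}$ estimates
for the second equation show that $\nabla\beta$ is bounded at infinity. Since
$\alpha\to0$, comparison with a multiple of $1/r$ in the first equation gives
$\alpha=O(1/r)$.

Modify $\beta$ in $B(0,\Lambda)$ to make it smooth. Then
$\nabla\beta-I=O(r^{-2})$ belongs to $L^{3/2}\cap L^6$, and
$\Delta(\beta-\kappa\cdot x)=\dive(\nabla\beta-I)$. By the Calder\'on--Zygmund
estimates, $\nabla\beta-\kappa\in L^{3/2}\cap L^6$. Therefore
$\beta-\kappa\cdot x$ is bounded.

For $\zeta\in\R^2$, write $\varphi_1=\zeta\cdot\nabla V_1=V_1(\alpha_1+i\beta_1)$.
Here $\alpha_1$ and $\nabla\alpha_1$ are $O(r^{-3})$, and
$\beta_1=\zeta\cdot x^\perp/r^2$. The field
$\langle\varphi,\nabla\varphi_1\rangle-\langle\varphi_1,\nabla\varphi\rangle$
is divergence free, so
\[
 \int_{|x|=R}f^2\big(\alpha\p_r\alpha_1-\alpha_1\p_r\alpha
 +\beta\p_r\beta_1-\beta_1\p_r\beta\big)=0 .
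\]
Let $R\to\infty$ along radii for which the average of
$|\nabla\alpha|+|\nabla\beta-\kappa|$ on the circle tends to $0$. The integral
tends to $-2\pi\,\zeta\cdot\kappa^\perp$, hence $\kappa=0$. Thus $\varphi$ is
bounded, and we conclude with Lemma \ref{vortex} and $\varphi(0)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{uniq}}

We drop the index $n$, and a tilde refers to $\tilde v$. Let
$\mathcal C=B(a^+,\Lambda)\cup B(a^-,\Lambda)$ and
\[
 \cN=|\bk-\tilde\bk|+\sum_\pm\min_{\gamma\in\R}
 \|v-e^{i\gamma}\tilde v\|_{C^1(B(a^\pm,2\Lambda))}\longrightarrow0 .
\]
If $\cN=0$, then $v/\tilde v$ is constant by analyticity. We assume that
$\cN>0$ along a subsequence and look for a contradiction.

\step{Step 1: a global estimate of the difference.}
Fix a smooth function $\mathfrak g$ on $[0,1]$ with $\mathfrak g(s)=1/(1-s)$
for $s\ls1/2$, and set
\[
 W=\mathfrak g(\eta)J,\qquad U=(\eta,\nabla\eta,W),\qquad
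 N=(W-J,\ |\nabla v|^2+\eta^2).
\]
These are smooth functions of $(v,\nabla v)$, invariant under phase shifts,
and so is $\curl W$. At infinity, $U$ and $N$ converge at the rate $|x|^{-2}$
to $U_\infty=(k^2,0,\bk)$ and to a constant $N_\infty$. We put
$U'=U-U_\infty$ and $N'=N-N_\infty$.

Outside $\mathcal C$, we have $W=\nabla\theta$, $\curl W=0$,
$|U|\ls K\sqrt\delta$ and
\[
 N=\Gamma(U):=\Big(\eta W,\ (1-\eta)|W|^2+\frac{|\nabla\eta|^2}{4(1-\eta)}+\eta^2\Big),
 \qquad D\Gamma(0)=0 .
\]
Also $N_\infty=\Gamma(U_\infty)$. By \eqref{hydro}, $\dive W=\dive N_1$ and
$(1-\frac12\Delta)\eta=N_2$. The Calder\'on--Zygmund and Sobolev inequalities
therefore give
\begin{equation}\label{lin}
 \|U'\|_{L^6}\ls K\|\curl W\|_{L^{3/2}}+K\|N'\|_{L^6}.
\end{equation}
The right-hand side is at most $K_\delta+K\sqrt\delta\|U'\|_{L^6}$. Thus, for
$\delta$ small, $\|U'\|_{L^6}\ls K_\delta$, and the same holds for $\tilde U'$.

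Being linear, \eqref{lin} also holds for the differences. In $\mathcal C$, we
have $|N'-\tilde N'|+|\curl(W-\tilde W)|\ls K\cN$. Outside $\mathcal C$, write
$\Gamma(U)-\Gamma(\tilde U)=G\,(U-\tilde U)$ with
$G=\int_0^1D\Gamma(\tilde U+s(U-\tilde U))\,ds$, and define $G_\infty$ in the
same way from $U_\infty$ and $\tilde U_\infty$. Then
\[
 |N'-\tilde N'|=|G(U'-\tilde U')+(G-G_\infty)(U_\infty-\tilde U_\infty)|
 \ls K\sqrt\delta\,|U'-\tilde U'|+K(|U'|+|\tilde U'|)\cN .
\]
Absorbing the first term, we obtain
\begin{equation}\label{diff}
 \|U'-\tilde U'\|_{L^6(\R^2)}\ls K_\delta\,\cN .
\end{equation}

\step{Step 2: blow-up at the zeros.}
Along a subsequence, $(\bk-\tilde\bk)/\cN\to\kappa$. Note that
$(k^2-\tilde k^2)/\cN\to0$. Translate so that $a^+=0$. Multiply $v$ and
$\tilde v$ by constant phases so that $v\to V_1$ and the minimum relative to
$a^+$ in the definition of $\cN$ is attained at $\gamma=0$. Let
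$\varphi_n=(v-\tilde v)/\cN$.

On any fixed annulus $\{\Lambda<|x|<R\}$, the quotient $v/\tilde v$ has degree
zero. We may thus write $v/\tilde v=e^{\alpha_n+i\beta_n}$, with
\[
 2\alpha_n=\ln\frac{1-\eta}{1-\tilde\eta},\qquad
 \nabla\beta_n=W-\tilde W,\qquad \beta_n=O(\cN)\quad\text{for }|x|<2\Lambda .
\]
By \eqref{diff} and Morrey's inequality, $\varphi_n$ is locally bounded. It
solves a linear elliptic system whose coefficients converge to those of
$L_{V_1}$. Hence a subsequence converges in $C^2_{\rm loc}$ to a solution
$\varphi$ of $L_{V_1}\varphi=0$, with $\varphi(0)=0$.

By \eqref{diff}, $\varphi$ satisfies the hypotheses of Lemma \ref{liouville}.
So $\kappa=0$ and $\varphi=itV_1$ for some $t\in\R$. This means that
$|\bk-\tilde\bk|=o(\cN)$ and
$\|v-e^{it\cN}\tilde v\|_{C^1(B(a^+,2\Lambda))}=o(\cN)$. The same argument
applies at $a^-$, after complex conjugation. We get $\cN=o(\cN)$, which is
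absurd. \qed

\section{Properties of waves of Morse index one and proof of Theorem \ref{main}}
\label{sec3}

In this section $\bk=(0,k)$, and we identify $\R^2$ with $\C$. We set
$\p=\frac12(\p_1-i\p_2)$ and
\[
 \eta'=\eta-k^2,\qquad S=\{\eta\gs\delta\},\qquad M=\int_{\R^2}|\eta'|^{3/2}.
\]
When $k^2<\delta$, the set $S$ is compact. We shall split it into cores that
look like $V_{\pm1}$ and a remainder. The inequality of Liu and Zhao bounds the
size of the remainder by $O(1)+k^{1/8}M$. Stability forces the cores to be
sparse, so that they exceed the size of the remainder by at most a factor
$\ln(1/k)$. Together these two facts give $M=O(\ln(1/k))$, which is enough to
pass to a limit configuration of point vortices.

\subsection{Tools for the vortex analysis}

\subsubsection{Regions without vortices}

Where $v\ne0$, we define the complex velocity $h_v=2i\p\theta$. Thus
$\zeta\cdot\nabla\theta=\Ima(\zeta h_v)$ for $\zeta\in\C$, and
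$\Ima\oint h_v\,dz=2\pi\deg v$ on any closed curve.

\begin{lemma}\label{free}
For $\delta$ small enough, if $\eta\ls\delta$ in $B(x,2R)$ with $R\gs1$, then
\[
 \Big(\fint_{B(x,R)}\eta^9\Big)^{1/9}\ls K\fint_{B(x,2R)}|\nabla\theta|^2+KR^{-4}.
\]
\end{lemma}

\begin{proof}
We have $\Delta\theta=\dive(\eta\nabla\theta)$. For small $\delta$, the
interior $L^{18}$ estimate of Meyers \cite{Mey} bounds
$(\fint_{B(x,3R/2)}|\nabla\theta|^{18})^{1/9}$ by
$K\fint_{B(x,2R)}|\nabla\theta|^2$. By \eqref{hydro} and
$|\nabla\rho|\ls K\eta$, we also have $(1-\Delta)\eta\ls2|\nabla\theta|^2$.
The maximum principle then gives, in $B(x,R)$,
\[
 \eta\ls(1-\Delta)^{-1}\big(2|\nabla\theta|^2\mathbf 1_{B(x,3R/2)}\big)+Ke^{-R/4},
\]
and the lemma follows.
\end{proof}

Given waves $v_n$, points $y_n$ and positive numbers $\ell_n,\kappa_n$, we say
that \emph{$v_n$ blows down to $h$} in an open set $\Omega$ if, as functions
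of $z\in\Omega$ with $x=y_n+\ell_nz$,
\begin{equation}\label{bd}
 \eta_n\to0\ \text{ locally uniformly},\qquad
 \kappa_n^{-1}h_{v_n}\to h\ \text{ and }\ \kappa_n^{-1}\nabla\rho_n\to0
 \ \text{ in }L^2_{\rm loc}.
\end{equation}
On a disc or an annulus, the equation $\Delta\theta=\dive(\eta\nabla\theta)$
shows that the harmonic function $\theta_0$ with $\theta-\theta_0\in H^1_0$
satisfies
\begin{equation}\label{harm}
 \|\nabla(\theta-\theta_0)\|_{L^2}\ls\|\eta\nabla\theta\|_{L^2}.
\end{equation}
Consequently, if $\eta_n\to0$ locally uniformly and $\kappa_n^{-1}h_{v_n}$ is
bounded in $L^2_{\rm loc}$, then a subsequence of $\kappa_n^{-1}h_{v_n}$
converges strongly in $L^2_{\rm loc}$, and its limit is holomorphic.

\subsubsection{The Hopf differential}

The Hopf differential $\omega=4\p v\,\p\bar v$ satisfies
\begin{equation}\label{hopf}
 \bar\p\omega=\tfrac12\p(\eta^2),\qquad\text{and}\qquad
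 \omega=4(\p\rho)^2-\rho^2h_v^2\quad\text{where }v\ne0 .
\end{equation}
It tends to $\omega_\infty=-k^2(1-k^2)$ at the rate $|x|^{-2}$. Therefore
\begin{equation}\label{beur}
 \omega-\omega_\infty=\cT g,\qquad g=\tfrac12(\eta^2-k^4)=\tfrac12\eta'^2+k^2\eta',
\end{equation}
where $\cT g(z)=-\frac1\pi\,{\rm p.v.}\int g(y)(z-y)^{-2}\,dy$ is the Beurling
transform, an isometry of $L^2$.

\begin{lemma}\label{CZ}
For $\delta$ small enough and $k^2<\delta$, if $\varpi=1$ or
$\varpi=(1+|x-x_0|)^{-1}$ with $x_0\in\R^2$, then
\[
 \int_{\R^2}|\eta'|^{3/2}\varpi\ls K\int_S\varpi .
\]
In particular $M\ls K|S|$, and $S\ne\emptyset$ if $|v|$ is not constant.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^{3/2}(\varpi\,dx)$. The weights $\varpi$ are
Muckenhoupt $A_1$ weights with a uniform constant. Hence $\cT$,
$(1-\frac12\Delta)^{-1}$ and $\nabla(1-\frac12\Delta)^{-1}$ are uniformly
bounded for this norm \cite[Chapter V]{Ste}. By \eqref{hydro},
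\[
 (1-\tfrac12\Delta)\eta'=(|\nabla v|^2-|\omega|)+(|\omega|-|\omega_\infty|)+2g .
\]
Outside $S$, we have
$0\ls|\nabla v|^2-|\omega|\ls2|\nabla\rho|^2\ls K\delta|\nabla\eta|$ and
$|g|\ls\delta|\eta'|$. On $S$, both quantities are bounded. With \eqref{beur},
we obtain
\[
 \|\eta'\|+\|\nabla\eta\|\ls K\delta(\|\eta'\|+\|\nabla\eta\|)+K\|\mathbf 1_S\| .
\]
The left-hand side is finite, and we absorb the first term on the right.
\end{proof}

\subsubsection{The inequality of Liu and Zhao}

Let $w=V_1^{-1}\circ v$, $\xi_j=(\p_jV_1)\circ w$ for $j=1,2$, and
\[
 \cD=\frac{|Dw\,Dw^t-{\rm Id}|^2}{1000\,(1+|w|^2)^3}.
\]
These functions are smooth. If $\cD\equiv0$, then $w$ is an isometry of the
plane and $v$ is a vortex $e^{i\gamma}V_{\pm1}(\cdot-a)$.

\begin{lemma}[after \cite{LZ}]\label{LZ}
For every wave, there is a locally Lipschitz vector field $\cF$ such that,
almost everywhere,
\[
 \sum_{j=1}^2\langle\xi_j,L_v\xi_j\rangle+\cD\ls|\omega|^2-\tfrac14\eta^4+\dive\cF,
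 \qquad |\cF|+|\xi_1|^2+|\xi_2|^2\ls K\eta .
\]
\end{lemma}

\begin{proof}
The first inequality is the computation of \cite[Sections 3 and 4]{LZ} before
integration. The condition $|v|\to1$ is used there only to justify the
integrals and to discard those of $|\omega|^2-\frac14\eta^4$ and of the
divergences. We keep these terms.

In this proof only, we use the notation of \cite{LZ}. Thus
$w=re^{i\vartheta}$, $A=|\nabla r|^2$, $B=r^2|\nabla\vartheta|^2$ and
$C=r\nabla r\cdot\nabla\vartheta$. The functions $T,H,Y,\tau$ of $r$ and the
matrix $\mathcal G(w)$ are defined there explicitly from $f$, and we set
$b=9rH/(40+9r^2)$. In pointwise form, the identities (3.5) and (4.4)--(4.6) of
\cite{LZ} read
\[
 \sum_j\langle\xi_j,L_v\xi_j\rangle+\mathcal S
 =\mathfrak a(A-1)^2+\mathfrak b(A-1)(B-1)+\mathfrak c(B-1)^2+\mathfrak dC^2
 +|\omega|^2-\tfrac14\eta^4+\dive\cF ,
\]
where $\mathcal S\gs0$ is a sum of squares and
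\begin{align*}
 \cF={}&\big(2rT^2+\tfrac12H'\big)\nabla r
 +\mathcal G_{\alpha\beta}\big(D^2w^\beta\,\nabla w^\alpha-\Delta w^\beta\,\nabla w^\alpha\big)\\
 &-\tfrac12\big[(Y+b)A+(H'-Y-b)B\big]\nabla r+(\tau+b)\,rC\nabla\vartheta .
\end{align*}
This field is locally Lipschitz across the zeros of $v$, as explained in
\cite[Section 4.1]{LZ}. By \cite[Lemma 4.1]{LZ}, which involves only the
profile $f$, the quadratic form in $(A-1,B-1,C)$ is at most $-\cD$.

It remains to prove the bounds. They are clear where $r\ls1$. Where $r\gs1$,
$\eta$ is comparable to $r^{-2}$, so $|\xi_j|^2\ls K\eta$. Differentiating
$f(r)=\rho$ and using Lemmas \ref{vortex} and \ref{point}, we find
\[
 |\nabla r|+|D^2r|\ls Kr,\qquad|\nabla\vartheta|+|D^2\vartheta|\ls K/r .
\]
Hence the components of $Dw$ and $D^2w$ are $O(r)$ along $e^{i\vartheta}$ and
$O(1)$ along $ie^{i\vartheta}$. By \cite[Section 4.1]{LZ}, these are the
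eigendirections of $\mathcal G$, with respective eigenvalues $O(r^{-4})$ and
$O(r^{-2})$, and
\[
 T=O(r^{-2}),\quad H=\tfrac12r^{-2}+O(r^{-4}),\quad H'=O(r^{-3}),\quad
 Y=-\tfrac12r^{-3}+O(r^{-5}),\quad \tau=O(r^{-5}).
\]
In particular $b=O(r^{-3})$ and $Y+b=O(r^{-5})$. Each term of $\cF$ is
therefore $O(r^{-2})$.
\end{proof}

\subsubsection{Moving the vortices}\label{ssmove}

Consider finitely many disjoint discs with centers $b_j$. In the $j$-th disc,
take a concentric annulus $A_j$ on which $v\neq0$. Take also a smooth cutoff
$\chi_j$, equal to $1$ inside the annulus and to $0$ outside, with
$\nabla\chi_j$ compactly supported in $A_j$. For $\zeta_j\in\C$ and a real
function $\phi\in C^\infty_c(\R^2)$, let
\begin{equation}\label{test}
 \xi=\sum_j\chi_j\,\zeta_j\cdot\nabla v+i\phi v .
\end{equation}
We have $L_v(\zeta_j\cdot\nabla v)=L_v(iv)=0$ and
$\langle iv,\nabla(\zeta_j\cdot\nabla v)\rangle
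-\langle\zeta_j\cdot\nabla v,i\nabla v\rangle=(\zeta_j\cdot\nabla)J$.
Integration by parts therefore gives
\begin{equation}\label{exact}
 \cB_v(\xi)=\int_{\R^2}\rho^2|\nabla\phi|^2
 +\sum_j\int_{A_j}|\nabla\chi_j|^2|\zeta_j\cdot\nabla v|^2
 +2(\zeta_j\cdot J)\nabla\chi_j\cdot\nabla\phi
 +2J\cdot(\zeta_j\cdot\nabla)(\phi\nabla\chi_j).
\end{equation}
Since $\rho\ls1$, this yields an upper bound that involves $v$ only on the
annuli.

Now let $h$ be holomorphic on $\bigcup A_j$, and let $\psi_j=\Ima(\zeta_jh)$.
If we replace $\rho$ by $1$ and $h_v$ by $h$, the right-hand side of
\eqref{exact} becomes
\[
 q_h(\zeta,\phi)=\int_{\R^2}\Big|\nabla\phi+\sum_j\psi_j\nabla\chi_j\Big|^2
 -2\sum_j\int_{A_j}\phi\,\nabla\chi_j\cdot\nabla\psi_j .
\]
Suppose that $v_n$ blows down to $h$ near $\bigcup\overline{A_j}$. Let $\xi_n$
be given by \eqref{test} with the functions $\chi_j((x-y_n)/\ell_n)$ and
$\kappa_n\phi((x-y_n)/\ell_n)$. Then \eqref{exact} shows that
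\begin{equation}\label{limsup}
 \kappa_n^{-2}\,\cB_{v_n}(\xi_n)\ls q_h(\zeta,\phi)+o(1),
\end{equation}
uniformly for $(\zeta,\phi)$ in bounded subsets of a finite dimensional space.

Split the Laurent series of $h$ on $A_j$ as $h_j^-+h_j^+$, where $h_j^-$
collects the negative powers, and set
\[
 \phi_\zeta=\sum_j(1-\chi_j)\Ima(\zeta_jh_j^-)-\chi_j\Ima(\zeta_jh_j^+).
\]
This function is smooth on $\R^2$ and decays like $1/|z|$. Truncating it at a
large radius $R$ changes $q_h$ by $O(R^{-2})$.

\begin{lemma}\label{hess}
We have $q_h(\zeta,\phi_\zeta)=\Rea\sum_{j,l}\sH_{jl}\zeta_j\zeta_l$, where
$\sH$ is the symmetric matrix
\[
 \sH_{jl}=-i\oint_{A_j}h\,(h_l^-)'\,dz .
\]
In particular, if $h_j^-=d_j/(z-b_j)$ for every $j$, then
\begin{equation}\label{Hjl}
 \sH_{jj}=-2\pi d_j\,(h_j^+)'(b_j),\qquad
 \sH_{jl}=-\frac{2\pi d_jd_l}{(b_j-b_l)^2}\quad(j\ne l).
\end{equation}
\end{lemma}

\begin{proof}
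Let $\Phi=\sum_l\Ima(\zeta_lh_l^-)$ and
$\Xi=\nabla\phi_\zeta+\sum_j\psi_j\nabla\chi_j$. On $A_j$, we have
$\phi_\zeta=\Phi-\chi_j\psi_j$ and $\Xi=\nabla\Phi-\chi_j\nabla\psi_j$. Away
from the supports of the $\nabla\chi_j$, $\phi_\zeta$ is harmonic. Hence
$\dive\Xi=-\sum_j\nabla\chi_j\cdot\nabla\psi_j$, so that
$\int\Xi\cdot\nabla\phi_\zeta=\sum_j\int\phi_\zeta\nabla\chi_j\cdot\nabla\psi_j$.
It follows that
\[
 q_h(\zeta,\phi_\zeta)
 =\sum_j\int\nabla\chi_j\cdot(\psi_j\Xi-\phi_\zeta\nabla\psi_j)
 =\sum_j\int\nabla\chi_j\cdot(\psi_j\nabla\Phi-\Phi\nabla\psi_j)
 =-\sum_j\oint_{A_j}(\psi_j\p_\nu\Phi-\Phi\p_\nu\psi_j).
\]
For holomorphic functions $G_1$ and $G_2$, the Cauchy--Riemann equations give
\[
 \oint\big(\Ima G_1\,\p_\nu\Ima G_2-\Ima G_2\,\p_\nu\Ima G_1\big)
 =-\Ima\oint G_1G_2'\,dz .
\]
This proves the formula. For $j\ne l$, we may replace $h$ by $h_j^-$ in
$\sH_{jl}$. The symmetry then follows by moving the contour from $A_j$ to $A_l$
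and integrating by parts. Finally, \eqref{Hjl} is a residue computation.
\end{proof}

We shall use two elementary facts about a complex symmetric matrix $\sH$. The
minimum of $\Rea\sum\sH_{jl}\zeta_j\zeta_l$ on the unit sphere is at most
$-\max|\sH_{jl}|$. Moreover, this form is negative definite on a real subspace
whose dimension is the rank of $\sH$.

\subsection{Vortices in a stable region}

Let $K_0=1+\sup|x|^2(1-|V_1|^2)$. We call a zero $a$ of $v$ \emph{regular} if
\[
 \|v(a+\cdot)-e^{i\gamma}V_{\pm1}\|_{C^1(B(0,8\Lambda))}\ls\varepsilon(\delta)
\]
for some $\gamma\in\R$ and some choice of sign. Here $\varepsilon(\delta)$ is
so small that $a$ is then the only zero in $B(a,8\Lambda)$, that it has degree
$\pm1$, and that
\begin{equation}\label{core}
 \eta\ls K_0|x-a|^{-2}\quad\text{in }B(a,8\Lambda).
\end{equation}
For small $\delta$, this implies $S\cap B(a,8\Lambda)\subset B(a,\Lambda/2)$.
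We say that $a$ is \emph{$\lambda$-isolated} if
$S\cap B(a,\lambda)\subset B(a,\Lambda)$.

The flow around an isolated zero may be much stronger than the flow of the
vortex itself. The next lemma shows that stability prevents this up to the
distance $\lambda^{3/5}$. What matters later is that $3/5>1/2$.

\begin{lemma}\label{one}
For $\delta$ small enough, the following holds. Let $\lambda\gs\Lambda$, and
let $a$ be a $\lambda$-isolated regular zero such that $v$ is stable in
$B(a,\lambda)$. Then, with $s=\lambda^{3/5}$,
\[
 \int_{s<|x-a|<2s}\eta^3\ls Ks^{-4}.
\]
\end{lemma}

\begin{proof}
Let $a=0$ and $t_0=2\sqrt{K_0}$. For $t_0\ls t\ls\lambda/2$, let
$e(t)=\|\nabla\theta\|_{L^2(t<|x|<2t)}$. We have $e(t)\ls Kt$. By \eqref{core}
and $|\nabla\theta|^2\ls2\eta$, we also have $e(t)<K_1:=\sqrt{10K_0}$ for
$t\ls4\Lambda$. Moreover $\eta\ls\delta$ for $s/2\ls|x|<\lambda$. By Lemma
\ref{free}, it is therefore enough to prove that $e<K_1$ on $[t_0,4s]$.

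Suppose that this fails for a sequence of waves with $\delta\to0$. Let
$t_1\in[4\Lambda,4s]$ be the first radius at which $e=K_1$, and let $t_*$
maximize $t^{-11/4}e(t)$ on $[t_1,\lambda/2]$. Since $e(t_*)\ls Kt_*$, we have
$t_*\ls Kt_1^{11/7}\ls K\lambda^{33/35}$. Thus $t_*\to\infty$ and
$\lambda/t_*\to\infty$. In addition, $e(t_*)\gs K_1$ and
\begin{equation}\label{growth}
 e(t)\ls\max\big(K_1,\ e(t_*)(t/t_*)^{11/4}\big)\qquad(t_0\ls t\ls\lambda/2).
\end{equation}
The functions $\eta(t_*\,\cdot)$ tend to $0$ locally uniformly in
$\C\setminus\{0\}$.

Assume first that $e(t_*)\to\infty$ along a subsequence. By \eqref{harm}, we
may assume that $t_*e(t_*)^{-1}h_v(t_*\,\cdot)$ converges in $L^2_{\rm loc}$
to a function $h$ that is holomorphic in $\C\setminus\{0\}$. This limit is not
zero, and $\|h\|_{L^2(t<|z|<2t)}\ls t^{11/4}$ for all $t>0$. As $11/4$ is not
an integer, all the Laurent coefficients of $h$ vanish, a contradiction.

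So $e(t_*)$ is bounded, and we may assume that $t_*h_v(t_*\,\cdot)\to h$. By
\eqref{growth} and the value of the degree,
\[
 h=\frac{d}z+\alpha_0+\alpha_1z,\qquad \Rea d=\pm1,\qquad
 \|h\|_{L^2(1<|z|<2)}\gs K_1 .
\]
The flux of $J$ through any circle is zero, so $d$ is real. By Lemma
\ref{free}, $\int\eta$ is bounded on each annulus
$\{t_*/R<|x|<Rt_*\}$. Hence $\int\eta^2+|\nabla\rho|^2\to0$ there, and
\eqref{bd} holds with $\ell_n=t_*$ and $\kappa_n=1/t_*$.

Test the first identity in \eqref{hopf} with $\chi(x/t_*)$, where
$\chi\in C_c^\infty$ equals $1$ near $0$. In the limit, $\int h^2\bar\p\chi=0$.
Thus $h^2$ has no residue, that is $\alpha_0=0$. Next, since
$\lambda/t_*\to\infty$, stability, \eqref{limsup} and \eqref{Hjl} give
$\Rea(-2\pi d\alpha_1\zeta^2)\gs0$ for all $\zeta\in\C$. So $\alpha_1=0$. But
then $\|h\|^2_{L^2(1<|z|<2)}=2\pi\ln2<K_1^2$, a contradiction.
\end{proof}

\begin{lemma}\label{two}
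There is a universal constant $T\gs2$ such that, for $\delta$ small enough,
the following holds. If $b_1\neq b_2$ are regular zeros, both
$\ell/4$-isolated with $\ell=|b_1-b_2|$, then $v$ is not stable in
$B(b_1,T\ell)$.
\end{lemma}

\begin{proof}
Suppose that $v$ is stable in this disc. We have $\ell\gs8\Lambda$, so Lemma
\ref{one} applies at both zeros with $\lambda=\ell/4$. Let $s=\lambda^{3/5}$.
On $A_j=\{s<|x-b_j|<2s\}$, set $h=2i\p\theta_0$, with $\theta_0$ as in
\eqref{harm}. Lemmas \ref{point} and \ref{one} give, in $L^2(A_j)$,
\[
 \|h\|\ls K,\qquad \|h_v-h\|+\|\eta h_v\|\ls Ks^{-2},\qquad\|\nabla\rho\|\ls Ks^{-1}.
\]
Choose $\chi_j$ with $|D^m\chi_j|\ls Ks^{-m}$ for $m\ls2$, and with
$\nabla\chi_j$ supported in $\{5s/4\ls|x-b_j|\ls7s/4\}$. Let $|\zeta|=1$.
Cauchy's estimates give $|\phi_\zeta|+s|\nabla\phi_\zeta|\ls K/s$ on these
supports. For $|z-b_j|\gs5s/4$, they also give
\[
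 h_j^-=\frac{d_j}{z-b_j}+O\Big(\frac s{|z-b_j|^2}\Big),\qquad
 \Rea d_j=\pm1,\qquad|d_j|\ls K ,
\]
with the corresponding estimate for the derivative. Hence
$|\sH_{12}|\gs2\pi\ell^{-2}(1-Ks/\ell)\gs\pi\ell^{-2}$.

Let $\phi$ be $\phi_\zeta$ truncated in $B(b_1,T\ell)$, at a cost
$K(T\ell)^{-2}$, and compare \eqref{exact} with $q_h$ term by term. We have
$|\zeta_j\cdot\nabla v|^2\ls|\nabla\rho|^2+(\zeta_j\cdot\nabla\theta)^2$ and
$|J-\nabla\theta_0|\ls|h_v-h|+\eta|h_v|$, so each error on the annuli is at
most $Ks^{-4}$. For the best choice of $\zeta$, Lemma \ref{hess} yields
\[
 0\ls\cB_v(\xi)\ls-\pi\ell^{-2}+K(T\ell)^{-2}+K\ell^{-12/5}.
\]
This is false if $T$ is large and $\delta$ is small.
\end{proof}

From now on $\delta$ is fixed, and $K$ may depend on it.

\subsection{Bounding the number of vortices}\label{sscount}

Let $v$ be a wave of nonconstant modulus with $\ind(v)\ls1$ and $k$ small. Let
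$Z$ be the finite set of its regular zeros, and let
\[
 S_b=S\setminus\bigcup_{a\in Z}B(a,\Lambda).
\]

\step{Step 1: the stability radius.}
Let $R_0$ be the infimum of the radii of the discs in which $v$ is not stable.
The first Dirichlet eigenvalue of the unit disc is larger than $1$, so
$R_0\gs1$. If $R_0$ is finite, choose $x_0$ such that $v$ is not stable in
$B(x_0,2R_0)$. Otherwise, take $x_0=0$. Set
\[
 \varrho(x)=\tfrac1{10}(R_0+|x-x_0|)\in[\tfrac1{10},+\infty].
\]
The disc $B(x,\varrho(x))$ either has radius less than $R_0$, or is disjoint
from $B(x_0,2R_0)$. Since $\ind(v)\ls1$, $v$ is stable in it in both cases.

As $\varrho$ is $\frac1{10}$-Lipschitz, there is a Whitney partition of unity
$\sum\phi_m^2=1$, subordinate to such discs, with
$\sum|\nabla\phi_m|^2\ls K\varrho^{-2}$. The identity
$\cB_v(\xi)=\sum\cB_v(\phi_m\xi)-\int|\xi|^2\sum|\nabla\phi_m|^2$ gives
\begin{equation}\label{hardy}
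 \cB_v(\xi)\gs-K\int_{\R^2}\frac{|\xi|^2}{\varrho^2}
 \qquad\text{for all }\xi\in C_c^\infty(\R^2,\C).
\end{equation}
This also holds, with right-hand side $0$, when $R_0=\infty$.

\step{Step 2: for $a\in Z$, let
$\lambda(a)=\min(\varrho(a),\dist(a,S_b))/(2T+6)$. The discs $B(a,\lambda(a))$
are pairwise disjoint, $v$ is stable in each of them, and $a$ is
$\lambda(a)$-isolated.}
Let $\ell(a)=\dist(a,Z\setminus\{a\})\gs8\Lambda$. It suffices to show that
$\ell(a)\gs2\lambda(a)$. Suppose not. Starting from $a$, move to a nearest
point of $Z$ as long as this divides $\ell(\cdot)$ by more than $2$. We end
with $b_1,b_2\in Z$ such that
\[
 \ell:=|b_1-b_2|=\ell(b_1)\ls\ell(a),\qquad\ell(b_2)\gs\ell/2,\qquad|b_1-a|\ls2\ell(a).
\]
The disc $B(b_1,T\ell)$ is contained in $B(a,\varrho(a))$ and does not meet
$S_b$. So $v$ is stable in it, and $b_1$ and $b_2$ are $\ell/4$-isolated. This
contradicts Lemma \ref{two}.

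\step{Step 3: let $F$ consist of $x_0$ and of a maximal $1$-separated subset of
$S_b$. With $\varpi=(1+|x-x_0|)^{-1}$, we have}
\begin{equation}\label{count}
 M\ls K\,\#F\,\ln(1/k),\qquad \int_S\varpi\ls K\,\#F .
\end{equation}
For $a\in Z$, the definitions give
\begin{equation}\label{sparse}
 \dist(a,F)\ls1+K\lambda(a).
\end{equation}
Assign each $a\in Z$ to a nearest point $y\in F$. By Step 2 and
\eqref{sparse}, for each $y\in F$ and each $R\gs1$, at most $K$ of the points
assigned to $y$ satisfy $R\ls1+|a-y|\ls2R$. Since $x_0\in F$, we have
$\varpi(a)\ls(1+|a-y|)^{-1}$. Summing over dyadic values of $R$ gives
$\sum_{a\in Z}\varpi(a)\ls K\#F$, and the second bound in \eqref{count}
follows.

In the same way, at most $K\#F\ln(1/k)$ points of $Z$ satisfy
$\dist(a,F)\ls k^{-4}$. Any other $a\in Z$ has $\lambda(a)\gs k^{-3}$, and we
apply Lemma \ref{one} with $\lambda=k^{-3}$ and $s=k^{-9/5}$. The average of
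$\eta$ on $\{s<|x-a|<2s\}$ is at most $Ks^{-2}\ls k^2/2$. By Jensen's
inequality, this annulus contributes at least $k^3s^2/K=k^{-3/5}/K$ to $M$.
These annuli are disjoint, so there are at most $Kk^{3/5}M$ such zeros. Lemma
\ref{CZ} now gives
\[
 M\ls K|S|\ls K(\#F+\#Z)\ls K\,\#F\ln(1/k)+Kk^{3/5}M ,
\]
and we absorb the last term.

\step{Step 4: with $t=k^{1/4}$ and $S_t=\{\eta\gs t\}$, we have}
\begin{equation}\label{defect}
 \int_{S_t}\cD\ls K\int_{\R^2}\frac{|\eta'|}{\varrho^2}+Kk^{1/8}M .
\end{equation}
By Lemma \ref{point}, $\eta'\gs t/K$ on the unit disc around any point of
$S_t$. So $S_t$ is covered by at most $Kt^{-3/2}M$ discs of radius $2$. Let
$L=k^{-3/4}$. Choose a smooth cutoff $0\ls\chi\ls1$, equal to $1$ on $S_t$,
with $|\nabla\chi|\ls K/L$, and supported in the $L$-neighborhood $\Omega$ of
$S_t$. Then $|\Omega|\ls KL^2t^{-3/2}M=Kk^{-15/8}M$. By H\"older's inequality,
\begin{equation}\label{errors}
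 k^2|\Omega|\ls Kk^{1/8}M,\qquad
 \frac1L\int_\Omega\eta\ls k^2|\Omega|+\frac{|\Omega|^{1/3}M^{2/3}}L\ls Kk^{1/8}M .
\end{equation}

Multiply the inequality of Lemma \ref{LZ} by $\chi^2$ and integrate. Since
$\cB_v(\chi\xi_j)=\int\chi^2\langle\xi_j,L_v\xi_j\rangle+|\nabla\chi|^2|\xi_j|^2$,
we get
\[
 \int_{S_t}\cD\ls-\sum_j\cB_v(\chi\xi_j)
 +\int\chi^2\big(|\omega|^2-\tfrac14\eta^4\big)+\frac KL\int_\Omega\eta .
\]
By \eqref{hardy}, the first term is at most
$K\int|\eta'|\varrho^{-2}+Kk^2|\Omega|$. For the second one, we use
$|\omega|^2-\frac14\eta^4\ls|\omega-\omega_\infty|^2-g^2+Kk^2$ and the equality
$\|\omega-\omega_\infty\|_{L^2}=\|g\|_{L^2}$, which follows from \eqref{beur}.
They bound it by
\[
 \int(1-\chi^2)g^2+Kk^2|\Omega|\ls t^{5/2}M+Kk^2|\Omega| ,
\]
because $|g|\ls t|\eta'|$ and $|\eta'|\ls t$ outside $S_t$. With
\eqref{errors}, this proves \eqref{defect}.

\step{Step 5: we have}
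\begin{equation}\label{apriori}
 \#F\ls K,\qquad M\ls K\ln(1/k).
\end{equation}
We first claim that there is a constant $R_1$ such that
\begin{equation}\label{quantum}
 \int_{B(y,R_1)}\cD\gs1/R_1\qquad\text{for all }y\in S_b .
\end{equation}
Otherwise, a sequence of waves centered at such points converges in
$C^2_{\rm loc}$ to a solution $V$ of (GL) with $1-|V(0)|^2\gs\delta$. By Lemma
\ref{point}, $|V|<1$ everywhere, and $\cD\equiv0$ for $V$. Hence
$V=e^{i\gamma}V_{\pm1}(\cdot-a)$, and $|a|\ls\Lambda/2$. This zero is
nondegenerate, so the waves have a regular zero close to $a$. This contradicts
$y\in S_b$.

For small $k$, Lemma \ref{point} shows that the discs in \eqref{quantum} lie
in $S_t$. Therefore $\#F\ls1+K\int_{S_t}\cD$. On the other hand, H\"older's
inequality, Lemma \ref{CZ} and \eqref{count} give
\[
 \int\frac{|\eta'|}{\varrho^2}
 \ls K\Big(\int|\eta'|^{3/2}\varpi\Big)^{2/3}\Big(\int\varpi^4\Big)^{1/3}
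 \ls K(\#F)^{2/3}.
\]
By \eqref{defect} and \eqref{count}, we deduce
$\#F\ls K(\#F)^{2/3}+Kk^{1/8}\ln(1/k)\,\#F$. For small $k$, this gives
\eqref{apriori}.

\subsection{Convergence to point vortices and proof of Proposition \ref{struct}}

We now consider a sequence as in Proposition \ref{struct}. We drop the index
$n$ and pass to subsequences freely. Constants may depend on the subsequence.

\step{Step 1: the form of the limits.}
Let $R=k^{-19/20}$. If $\dist(x,S)\gs2R$, then Lemmas \ref{point} and
\ref{free} and \eqref{apriori} give
\[
 \eta(x)\ls KR^{2/9}\Big(\fint_{B(x,R)}\eta^9\Big)^{1/9}
 \ls KR^{2/9}\big(k^2+M^{2/3}R^{-4/3}+R^{-4}\big)=o(k),
\]
since $R^{2/9-4/3}=k^{19/18}$. Hence also $|\nabla\rho(x)|=o(k)$. Define the
measure and its mass
\[
 \nu=\frac1{2\pi}\eta'^2\,\mathbf 1_{\{\dist(\cdot,S)<2R\}}\,dx,\qquad m=\nu(\R^2).
\]
We have $m\ls KM$. Moreover $\nu(B(x,1))\gs1/K$ for $x\in S$, so $m\gs1/K$.
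Write $g=\pi\nu+g_1$, where $|g_1|\ls k|\eta'|$. By \eqref{hopf} and
\eqref{beur}, on $\{\dist(\cdot,S)>2R\}$,
\begin{equation}\label{expand}
 \rho^2h_v^2=k^2+\int\frac{d\nu(y')}{(x-y')^2}-\cT g_1+o(k^2),\qquad
 \|\cT g_1\|_{L^{3/2}}\ls KkM^{2/3}.
\end{equation}

Take points $y$ and scales $\ell\gs1/(Kk)$. Assume that the sets $(S-y)/\ell$
converge to a closed set $\Sigma$, locally in the Hausdorff sense. Assume also
that
\[
 k^{-2}\int(y+\ell z-y')^{-2}\,d\nu(y')\longrightarrow G(z)
\]
locally uniformly outside $\Sigma$. We have $R/\ell\to0$, and the $L^{3/2}$
norm of $k^{-2}\cT g_1(y+\ell\,\cdot)$ is at most $Kk^{1/3}M^{2/3}\to0$. By
\eqref{expand} and \eqref{harm}, $v$ blows down, with $\kappa_n=k$, to a
holomorphic function $h$ on $\C\setminus\Sigma$ such that
\begin{equation}\label{square}
 h^2=1+G .
\end{equation}
Note that for $\mu>0$, the function $1+\mu z^{-2}$ has simple zeros. It is
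therefore not the square of a holomorphic function near these zeros.

\step{Step 2: we have $\lambda(a)\ls K\sqrt m/k$ for all $a\in Z$.}
Suppose that $k\lambda(a)/\sqrt m\to\infty$ for some $a\in Z$. Since $a$ is
$\lambda(a)$-isolated, the part of $\nu$ in $B(a,\lambda(a)/2)$ is supported in
$B(a,3R)$. Its mass $m_a$ lies between $1/K$ and $m$. Apply Step 1 with $y=a$
and $\ell=\sqrt{m_a}/k$. The rest of $\nu$ contributes
$O(m/(k\lambda(a))^2)\to0$. Hence $\Sigma=\{0\}$ and $G=z^{-2}$, which is
incompatible with \eqref{square}.

\step{Step 3: the limit at the scale $\ell=\sqrt m/k$.}
By Step 2 and \eqref{sparse}, $\nu$ is supported in
$\bigcup_{y\in F}B(y,K\ell)$. Since $\#F\ls K$, one of these discs has mass at
least $m/K$. We apply Step 1 at its center $y$. The set $\Sigma$ is compact.
The rescaled measures $\nu/m$ converge vaguely to a finite measure
$\nu_\infty\ne0$ carried by $\Sigma$, and
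$G(z)=\int(z-y')^{-2}\,d\nu_\infty(y')$.

Let $F_\infty$ be the finite set of limit points of $(F-y)/\ell$. By
\eqref{sparse} and Step 2 of subsection \ref{sscount}, each
$b\in\Sigma\setminus F_\infty$ is isolated in $\Sigma$ and comes from exactly
one regular zero. In particular, $\Sigma$ is countable.

At such a point $b$, the function $h^2-\nu_\infty(\{b\})(z-b)^{-2}$ is
holomorphic. So $h$ has at most a simple pole at $b$, with a real residue
whose square is $\nu_\infty(\{b\})$. Computing the degree, we see that this
residue is $\pm\lim1/(k\ell)=\pm\lim m^{-1/2}$. All these points therefore have
the same mass, and $\nu_\infty$ has finitely many atoms $b_1,\dots,b_N$.

Thus $h^2$ is rational. Countable closed sets are removable for bounded
holomorphic functions, so
\begin{equation}\label{rational}
 h=h_0+\sum_{j=1}^N\frac{d_j}{z-b_j},\qquad
 h^2=1+\sum_{j=1}^N\frac{d_j^2}{(z-b_j)^2},\qquad
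 h_0=\pm1,\quad d_j\in\R\setminus\{0\}.
\end{equation}
By the last remark of Step 1, $N\gs2$.

Choose small annuli $A_j$ around the $b_j$ whose closures avoid the countable
compact set $\Sigma\cup F_\infty$. The matrix $\sH$ of Lemma \ref{hess} is
given by \eqref{Hjl}, and it is not zero. After truncating $\phi_\zeta$,
\eqref{limsup} shows that
\begin{equation}\label{rank}
 \ind(v)\gs\operatorname{rank}\sH\gs1 .
\end{equation}
Hence $\ind(v)=1$ and $\sH$ has rank one.

\step{Step 4: we have $R_0\gs\ell/K$.}
Suppose that $R_0/\ell\to0$. Take $\zeta$ and a compactly supported $\phi$ with
$q_h(\zeta,\phi)<0$. If $(x_0-y)/\ell$ has a finite limit $z_0$, then
$z_0\in F_\infty$ lies outside the closed annuli. We then modify $\phi$ so
that it is constant near $z_0$. This can be done with an arbitrarily small
change in $\int|\nabla\phi|^2$, and so it keeps $q_h<0$.

In all cases, the test function $\xi_n$ of \eqref{limsup} satisfies
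$\cB_v(\xi_n)<0$, and its coefficients $\chi_j$ and $\phi$ are constant on
$B(x_0,2R_0)$. Therefore $L_v\xi_n=0$ in this disc. There is also a function
$\varphi_0$ supported in this disc with $\cB_v(\varphi_0)<0$. The two functions
are orthogonal for $\cB_v$, so $\ind(v)\gs2$, a contradiction.

\step{Step 5: all the vortices are regular, and their number is bounded.}
By Step 4 and H\"older's inequality,
$\int|\eta'|\varrho^{-2}\ls KM^{2/3}R_0^{-4/3}\to0$. So \eqref{defect} gives
\begin{equation}\label{nodefect}
 \int_{S_t}\cD\to0 .
\end{equation}
By \eqref{quantum}, $S_b$ is empty. Thus $F=\{x_0\}$, $y=x_0$ and
$\lambda(a)=\varrho(a)/(2T+6)$. Steps 2 and 4 give $Z\subset B(x_0,K\ell)$ and
$\lambda(a)\gs\ell/K$ for $a\in Z$.

It follows that $\#Z\ls K$, and then that $m\ls KM\ls K|S|\ls K$. Every point
of $\Sigma$ now comes from exactly one regular zero, and it is a pole of $h$
with residue $\pm\lim m^{-1/2}\neq0$. Hence $N=\#Z$, and $d_j$ has the sign of
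the degree of the corresponding zero.

\step{Step 6: there are exactly two vortices.}
In \eqref{rational}, $h^2$ has no residue at $b_j$. This means that
\begin{equation}\label{force}
 h_0+\sum_{l\ne j}\frac{d_l}{b_j-b_l}=0\qquad(1\ls j\ls N).
\end{equation}
By \eqref{Hjl} and \eqref{rational}, the rows of $\sH$ sum to zero. Therefore
\[
 \sum_l\sH_{jl}b_l=\sum_{l\ne j}\sH_{jl}(b_l-b_j)
 =2\pi d_j\sum_{l\ne j}\frac{d_l}{b_j-b_l}=-2\pi h_0d_j .
\]
So the vector $(d_j)$ spans the range of the symmetric rank one matrix $\sH$.
Hence $\sH_{jl}=\mu d_jd_l$ for some $\mu\in\C$. In view of \eqref{Hjl}, the
number $(b_j-b_l)^2$ is the same for all $j\ne l$.

Three distinct points cannot have this property. Indeed, it would force
$b_3-b_1=-(b_2-b_1)$, and then $(b_2-b_3)^2=4(b_2-b_1)^2$. Thus $N=2$, and
\eqref{force} gives $d_1=-d_2$.

We have shown that $v$ has exactly two zeros $a^\pm$, of degrees $\pm1$, that
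their distance is of order $1/k$, and that
$S\subset B(a^+,\Lambda)\cup B(a^-,\Lambda)$. By \eqref{nodefect} and Lemma
\ref{point}, every local limit of $v(a^\pm+\cdot)$ has $\cD\equiv0$. As it
vanishes at the origin, it equals $V_{\pm1}$ up to a phase. The subsequence is
therefore a pair sequence, and Proposition \ref{struct} is proved. \qed

\subsection{Proof of Theorem \ref{main} completed}

Let $v^c$ be the wave associated with $Q_c$ by \eqref{transf}. By Theorem
\ref{thQ} and elliptic regularity, $(v^{c_n})$ is a pair sequence whenever
$c_n\to0$. In particular, for small $c$, $v^c$ has exactly two zeros, of
degrees $\pm1$, and their distance $\mathsf d(c)$ tends to $+\infty$ as
$c\to0$. Zeros of nonzero degree persist under small uniform perturbations, so
$\mathsf d$ is continuous.

Suppose that the uniqueness statement fails for solutions $u_n$ with speeds
$c_n\to0$. By Proposition \ref{struct}, we may assume that the associated
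waves $v_n$ form a pair sequence, with zeros $a_n^\pm$. By the intermediate
value theorem, there are $c_n'\to0$ such that
$\mathsf d(c_n')=|a_n^+-a_n^-|$. Composing $v^{c'_n}$ with a rotation and a
translation, we obtain a pair sequence $(\tilde v_n)$ with the same zeros
$a_n^\pm$.

By Proposition \ref{uniq}, $v_n/\tilde v_n$ is constant for large $n$. The two
wave vectors are then equal. Hence $c_n'=c_n$ and the rotation is the
identity. So $u_n=Q_{c_n}(\cdot-X_n)e^{i\gamma_n}$ for some $X_n$ and
$\gamma_n$, a contradiction.

Finally, for small $c$, the solution given by Theorem \ref{thMP} is $Q_c$ up
to the invariances. Hence $\ind(Q_c)\ls1$, and Proposition \ref{struct} shows
that $\ind(Q_c)=1$ for small $c$. \qed

\subsection{Some remarks on speeds that are not small}\label{ssrem}

It is natural to expect that Corollary \ref{cor} holds under the sole
assumption that $P_2(u)$ is large. We have not proved this. In view of Theorem
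\ref{main}, it would be enough to bound the momentum of the travelling waves
of index at most one with $c_0\ls c<\sqrt2$. Our argument does not give such a
bound, because the error $k^{1/8}M$ in \eqref{defect}, which comes from the
flow at infinity, can be absorbed only when $k$ is small. The uniqueness of
the minimizer for $E_{\min}(\mathfrak p)$ at every $\mathfrak p>0$ is not
settled here either.

\end{document}
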